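\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\ba}{\mathbb A}
\newcommand{\bc}{\mathbb C}
\newcommand{\bq}{\mathbb Q}
\newcommand{\br}{\mathbb R}
\newcommand{\bz}{\mathbb Z}
\newcommand{\mn}{\mathcal N}
\newcommand{\ml}{\mathcal L}
\newcommand{\mo}{\mathcal O}
\newcommand{\ms}{\mathcal S}
\newcommand{\mpp}{\mathcal P}
\newcommand{\mt}{\mathcal T}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\DeclareMathOperator{\Ind}{Ind}
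\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Fourier--Jacobi coefficients on $\UU(n,1)$]{The Ramanujan--Petersson bound for Fourier--Jacobi coefficients on $\UU(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a cusp form of weight $k$ on a noncompact congruence quotient of the complex $n$-ball. For all large $n$ we prove that its Fourier--Jacobi coefficients satisfy $\|F_m\|^2\ll m^{k-1+\epsilon}$. The exponent is optimal, and the result is the analogue on the ball of a conjecture of Kohnen for Siegel cusp forms. The proof applies to non-holomorphic cusp forms as well. Except for theta lifts from small unitary groups, it gives an asymptotic formula whose main term is a product of local integrals of matrix coefficients.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

At a cusp of a ball quotient, a modular form is expanded in theta functions, and the Ramanujan--Petersson problem asks how fast their norms grow.

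Let $E$ be an imaginary quadratic field, $V$ an isotropic Hermitian space over $E$ of signature $(n,1)$, and $G=\UU(V)$. The choice of a cusp identifies the ball with a domain
\[
\{(\tau,w)\in\bc\times\bc^{n-1}:\ y=\im\tau-Q_0(w)>0\},
\]
where $Q_0$ is a positive Hermitian form. Let $F$ be a holomorphic cusp form of weight $k$ for a congruence subgroup of $G(\bq)$, the weight being normalized so that $y^{k/2}|F|$ is invariant. Write
\[
F(\tau,w)=\sum_{m>0}F_m(w)e^{2\pi i m\tau},\qquad \|F_m\|^2=\int|F_m(w)|^2e^{-4\pi mQ_0(w)}\,dw.
\]
Here $m$ runs over rational numbers of bounded denominator, and the integral is over the abelian variety attached to the cusp. Since closed horospheres equidistribute, $y^k\sum_m\|F_m\|^2e^{-4\pi my}$ has a positive limit as $y\to0$ when $F\neq0$. This gives Hecke's bound $\|F_m\|^2\ll m^k$ and shows that no exponent below $k-1$ is possible.

\textbf{Our main result} is that the exponent $k-1+\epsilon$ is attained in all large dimensions.

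\begin{theorem*}
Suppose $n\geqs2000$. For every holomorphic cusp form $F$ of weight $k$ and any congruence level, at every cusp and for every $\epsilon>0$,
\[
\|F_m\|^2\ll_{F,\epsilon}m^{k-1+\epsilon}.
\]
\end{theorem*}

\noindent We deduce this from Theorem \ref{main}, which treats arbitrary cusp forms on $G(\ba)$. Call a cuspidal representation \emph{exceptional} if it is the theta lift of a cuspidal representation of a unitary group in fewer than $\frac{n-1}{2}$ variables. For non-exceptional representations, Theorem \ref{main} removes the $\epsilon$ and gives an asymptotic formula for the individual norms. The number $2000$ has not been optimized. The method does need $n$ to be large, and it says nothing about Picard modular surfaces.

We compare the theorem with earlier work.

\smallskip
(a) For $n=1$ the same bound is Deligne's theorem \cite{deligne}. For $n\geqs2$ we know of no earlier proof of it for all cusp forms. The theta function $F_m$ lies in a space of dimension about $m^{n-1}$, and its norm is not given by a Hecke eigenvalue.

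\smallskip
(b) For Siegel cusp forms of degree two, the corresponding bound was conjectured by Kohnen \cite{kohnen-survey}, who obtained the exponent $k-\frac49+\epsilon$ by the Rankin--Selberg method \cite{kohnen}. Wang and Yi \cite{wang-yi} recently reached $k-\frac23+\epsilon$. The conjectured exponent is known for Saito--Kurokawa lifts \cite{kohnen-sengupta} and for Ikeda lifts \cite{kumar-paul}. In the Siegel case a Fourier--Jacobi coefficient has a modular variable and a Fourier expansion of its own. On the ball the abelian variety is fixed, and this structure is absent.

\smallskip
The proof runs as follows. The number $\|F_m\|^2$ is a Fourier coefficient of the correlation, along a horosphere, of $F$ with its translate by a central unipotent element $z$. By Dirichlet's approximation theorem, it is enough to show that this correlation decays faster than the inverse square of the adelic height of $z$. The spectral gap of $G$ is too small for this, because of theta lifts from very small groups. We therefore average over a large unipotent subgroup at an auxiliary split prime $p$, which preserves the adelic horosphere and commutes with $z$. After the Cauchy--Schwarz inequality the two translations can be interchanged, and we are left with the matrix coefficient at $z$ of a highly ramified function. The troublesome theta lifts have only small $\GL_{n+1}(\bz_p)$-types, so this function is almost orthogonal to them. The argument needs $F$ itself to be non-exceptional. Exceptional forms are estimated directly from the theta kernel.

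Several of these steps have known sources. Averaging a period and interchanging commuting translations is a device of Venkatesh \cite{venkatesh} and Michel--Venkatesh \cite{michel-venkatesh}. That a representation which is small at one place is small at all places is the theme of Howe's theory of rank, applied to Hecke eigenvalues in \cite{dhl}. Bergeron, Millson and M\oe glin \cite{bmm} used the endoscopic classification and poles of $L$-functions to identify very non-tempered representations with theta lifts. Our treatment of ramified places follows an idea of Luo--Rudnick--Sarnak \cite{lrs}.

Apart from standard representation theory, we use three global results, stated in Section \ref{sec-cusp}. One of them is weak base change for unitary groups \cite{chen-zou}. It rests on Mok's classification \cite{mok}, whose last missing ingredients are supplied by the preprints \cite{agikms,halleck}.

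\setcounter{section}{-1}
\section{Notations}

Let $\ba$ be the adele ring of $\bq$, with the measure for which $\bq\backslash\ba$ has volume $1$. Let $\psi$ be the character of $\bq\backslash\ba$ with $\psi_\infty(x)=e^{2\pi ix}$. The height of $x\in\ba$ is
\[
H(x)=\prod_v\max(1,|x_v|_v).
\]
The finite adeles of height $q$ have volume at most $q$, so $H^{-s}$ is integrable on $\ba$ for $s>2$.

Put $N=n+1$ and $d=n-1$, and assume $n\geqs2000$ throughout. Write $V=Ee\oplus V_0\oplus Ef$, where $e,f$ are isotropic, $(e,f)=1$, and $V_0=\{e,f\}^\perp$ is positive definite. Matrices are written in blocks with respect to this decomposition. Let $\mo$ be the ring of integers of $E$, and fix a nonzero $\delta\in\mo$ with $\bar\delta=-\delta$.

The stabilizer of $Ee$ is $P=TMU$. Here $M=\UU(V_0)$, the torus $T$ consists of the elements $t(b)=\mathrm{diag}(b,1,\bar b^{-1})$, and $U$ is a Heisenberg group whose center consists of the elements
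\[
z(x):v\longmapsto v+x\delta(v,e)e.
\]
Let $U^-$ be the opposite unipotent radical, and put
\[
J=MU,\qquad B=TU^-,\qquad a_y=t(\sqrt y)\in T(\br)\quad(y>0).
\]
Then $z(x)$ is central in $J$, and $t(b)z(x)t(b)^{-1}=z(b\bar bx)$. The quotients $[G]=G(\bq)\backslash G(\ba)$, $[J]$, etc.\ carry their invariant probability measures. Note that $[J]$ is compact. Right translation is denoted by $R$.

Fix a maximal compact subgroup $K_\infty\subset G(\br)$ which stabilizes a negative line in $\bc e\oplus\bc f$. Automorphic forms are $K_\infty$-finite. Fix an integral lattice $\mo e\oplus L_0\oplus\mo f$, and let $K_f=\prod_pK_p$ be its principal congruence subgroup of some level $N_0$. A prime $p$ is \emph{good} if it splits in $E$ and is prime to $2N_0\delta\,\mathrm{disc}(L_0)$. For such $p$ we identify $G(\bq_p)$ with $\GL_N(\bq_p)$, so that $K_p=\GL_N(\bz_p)$ and $M(\bq_p)$ is the middle block $\GL_d(\bq_p)$.

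For a continuous function $\varphi$ on $[G]$ and a rational number $m\geqs1$, set
\[
\varphi_m(g)=\int_{\bq\backslash\ba}\varphi(z(x)g)\psi(-mx)\,dx,\qquad
\mn_m(\varphi)=\int_{[J]}|\varphi_m(ja_{1/m})|^2\,dj.
\]
Induction and Jacquet modules are normalized. Implied constants may depend on $V$, $N_0$, $\epsilon$ and the cusp form under consideration.

\section{Exponents and Matrix Coefficients}

This section is local. Its results are Lemma \ref{decay}, on the decay of matrix coefficients along $z(x)$, and Lemma \ref{small}, on the $K_p$-types of a translated spherical vector.

\subsection{Exponents and $L$-factors}

Let $V'$ be $V$ or $V_0$, and put $G'=\UU(V')$. For a finite place $w$ of $E$ above $v$, let $P_w\subset G'(\bq_v)$ be the stabilizer of an isotropic line in $V'\otimes_EE_w$. If $v$ splits, any line will do. The Levi subgroup of $P_w$ has a factor $E_w^\times$.

\begin{definition}
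Let $\kappa>0$. An irreducible admissible representation $\sigma_v$ of $G'(\bq_v)$ \emph{has exponent at most $\kappa$} in the following cases.
\begin{itemize}
\item[(i)] $v$ is finite, and for each $w\mid v$, every character of $E_w^\times$ occurring in the Jacquet module of $\sigma_v$ along $P_w$ has absolute value $|\cdot|_w^{-\lambda}$ with $\lambda\leqs\kappa$.
\item[(ii)] $v=\infty$, and $\sigma_v$ is either tempered or a subquotient of $\Ind_P^G(\chi|\cdot|_\bc^\lambda\otimes\tau)$ with $\chi,\tau$ unitary and $0\leqs\lambda\leqs\kappa$.
\end{itemize}
\end{definition}

An unramified representation embeds in the antidominant principal series with its Satake parameter. So if it has exponent at most $\kappa$, the real parts of its Satake exponents lie in $[-\kappa,\kappa]$.

Let $L(s,\sigma_v\times\eta_v)$ be the standard $L$-factor defined by the doubling method \cite{lapid-rallis,yamana}. It has no zeros. If $v$ does not split and $\sigma_v$ is the Langlands quotient of $\tau_1|\cdot|^{\lambda_1}\times\dots\times\tau_l|\cdot|^{\lambda_l}\rtimes\tau_0$, with $\tau_1,\dots,\tau_l$ unitary square-integrable, $\tau_0$ tempered and $\lambda_i>0$, then
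\begin{equation}\label{mult}
L(s,\sigma_v\times\eta_v)=L(s,\tau_0\times\eta_v)\prod_{i=1}^lL(s+\lambda_i,\tau_i\otimes\eta_v)L(s-\lambda_i,\tau_i^*\otimes\eta_v),
\end{equation}
where $\tau_i^*$ is the conjugate dual of $\tau_i$. If $v$ splits, the factor is $L(s,\sigma_v\otimes\eta_w)L(s,\sigma_v^\vee\otimes\eta_{\bar w})$.

\begin{lemma}\label{pole}
Suppose $L(s,\sigma_v\times\eta_v)$ is holomorphic in $\re(s)>\kappa$ for every unitary character $\eta_v$ of $E_v^\times$. Then $\sigma_v$ has exponent at most $\kappa$.
\end{lemma}

\begin{proof}
If $v=\infty$ and $\sigma_v$ is not tempered, then $l=1$ and $\tau_1$ is a character. For $\eta_v=(\tau_1^*)^{-1}$, the factor \eqref{mult} has a pole at $\lambda_1$. Hence $\lambda_1\leqs\kappa$.

Let $v$ be finite and non-split. Suppose $\chi|\cdot|^{-\lambda}$ occurs in the Jacquet module, with $\chi$ unitary and $\lambda>0$. By the geometric lemma, it comes from a Jacquet module of $\tau_0$, of some $\tau_i|\cdot|^{\lambda_i}$, or of some $\tau_i^*|\cdot|^{-\lambda_i}$. Casselman's criterion excludes the first two cases. In the third, $\tau_i^*$ is the twist by $\chi$ of the Steinberg representation of some $\GL_j$, and $\lambda=\lambda_i-\frac{j-1}2$. Then $L(s-\lambda_i,\tau_i^*\otimes\chi^{-1})=\zeta_{E_v}(s-\lambda)$ has a pole at $\lambda$, so $\lambda\leqs\kappa$. At a split place, apply the same argument to the Langlands data of $\sigma_v$ and of $\sigma_v^\vee$.
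\end{proof}

\subsection{The estimate of matrix coefficients}

We need the following bound to be uniform in the representation.

\begin{lemma}\label{decay}
Fix $\kappa>0$ with $A:=N-1-2\kappa>0$, a prime $p$, and a finite set $\mathfrak F$ of $K_\infty$-types. Let $\pi$ be an irreducible unitary representation of $G(\ba)$ whose local components all have exponent at most $\kappa$. If $\xi_1,\xi_2\in\pi$ have $K_\infty$-types in $\mathfrak F$ and are fixed by $K_v$ for all finite $v\neq p$, then
\[
|\langle\pi(z(x))\xi_1,\xi_2\rangle|\ll\|\xi_1\|\|\xi_2\|\prod_{v\neq p}\max(1,|x_v|_v)^{-A+\epsilon},
\]
with a constant independent of $\pi$.
\end{lemma}

\begin{proof}
It suffices to bound the norm of the compression of $\pi_v(z(x_v))$ to the relevant subspace for each $v\neq p$ with $|x_v|_v>1$. A constant factor at each such place is absorbed by the $\epsilon$. By the Cartan decomposition of $\SL_2$, the element $z(x_v)$ lies in $C_v\,t(x_v^{-1})\,C_v$ for a compact set $C_v$, and $C_v=K_v$ for almost all $v$. The modulus character is $\delta_P(t(b))=|b|_E^{N-1}$.

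(i) Let $v=l$ be a prime outside a fixed finite set, so that $K_l$ is hyperspecial and $\pi_l$ is unramified. Its spherical function at $t(l^j)$ is at most $l^{2\kappa j}\,\Xi(t(l^j))$ in absolute value. By Macdonald's formula this is $O((1+j)^{O(1)}l^{-Aj})$, uniformly in $l$.

(ii) Let $v=l$ be one of the remaining primes. Choose a compact open subgroup $K'$ with an Iwahori decomposition along $P$, so small that it fixes the translates of $K_l$-fixed vectors by the compact sets that occur. Let $\mt$ be the compression of $\pi_l(t(l))$ to $\pi_l^{K'}$. Then $\mt^j$ is the compression of $\pi_l(t(l^j))$. The nonzero eigenvalues of $\mt$ are values at $t(l)$ of $\delta_P^{1/2}\chi$, with $\chi$ occurring in the Jacquet module along $P$ \cite[\S4]{casselman}. They therefore have absolute value at most $l^{-A}$. Moreover $\|\mt\|\leqs1$, and $\dim\pi_l^{K'}$ is bounded independently of $\pi_l$ \cite{bernstein}. Putting $\mt$ in triangular form in an orthonormal basis gives $\|\mt^j\|\ll(1+j)^{O(1)}l^{-Aj}$.

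(iii) Let $v=\infty$. We use the spectral radius argument of \cite{chh}. Let $\Xi_\kappa$ be the positive spherical function of $\Ind_P^G|\cdot|_\bc^\kappa$. Every $K_\infty$-finite matrix coefficient of $\pi_\infty$ is $O(\Xi_\kappa)$, with a constant that may depend on the coefficient. The compression $\mt$ of $\pi_\infty(g)$ to the types in $\mathfrak F$ is given by a measure dominated by $C_{\mathfrak F}$ times the bi-invariant probability measure on $K_\infty gK_\infty=K_\infty g^{-1}K_\infty$. The functional equation of $\Xi_\kappa$ gives
\[
\langle(\mt^*\mt)^j\xi,\xi\rangle\ll_\xi(C_{\mathfrak F}\,\Xi_\kappa(g))^{2j}.
\]
Letting $j\to\infty$, we find $\|\mt\|\leqs C_{\mathfrak F}\,\Xi_\kappa(g)$. Finally $\Xi_\kappa(z(x_\infty))\ll|x_\infty|^{-A}$.
\end{proof}

\subsection{Small $K_p$-types}

Fix a good prime $p$. Let $K_p'$ be the group of elements of $\SL_N(\bz_p)$ that fix the first $20$ standard basis vectors.

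\begin{definition}
A $K_p$-type is \emph{small} if it has a nonzero $K_p'$-fixed vector. In any unitary representation of $K_p$, we write $\mpp$ for the orthogonal projection to the sum of the small isotypic components.
\end{definition}

Put $c=\lfloor N/8\rfloor$. For $\ell\geqs0$ consider the compact group
\[
Y_\ell=\left\{\begin{pmatrix}1_c&p^{-\ell}X\\0&1_{d-c}\end{pmatrix}:X\in\mathrm{Mat}_{c\times(d-c)}(\bz_p)\right\}\subset M(\bq_p),
\]
with its probability Haar measure.

\begin{lemma}\label{small}
Let $\pi_p$ be irreducible and unitary, with exponent at most $\frac N4+1$. For every $K_p$-fixed vector $\xi\in\pi_p$,
\[
\int_{Y_\ell}\|\mpp\pi_p(u)\xi\|^2\,du\ll_p p^{-16N\ell}\|\xi\|^2.
\]
\end{lemma}

\begin{proof}
Suppose $\|\xi\|=1$. Let $\omega$ be the spherical function of $\pi_p$, and let $\omega_+$ be the spherical function whose exponents are the real parts of those of $\omega$. Then $|\omega|^2\leqs|\omega|\leqs\omega_+$.

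Let $u\in Y_\ell$ correspond to a matrix $X$ with elementary divisors $p^{e_1},\dots,p^{e_c}$, where $e_1\leqs\dots\leqs e_c$. Both $u$ and $u^{-1}$ have Cartan type $(\lambda_1,\dots,\lambda_c,0,\dots,0,-\lambda_c,\dots,-\lambda_1)$, with $\lambda_i=\max(\ell-e_i,0)$. For a $K_p$-type $\tau$ with character $\chi_\tau$, the squared norm of the $\tau$-component of $\pi_p(u)\xi$ is
\[
\dim\tau\int_{K_p}\overline{\chi_\tau(k)}\,\omega(u^{-1}ku)\,dk
\leqs\dim\tau\Big(\int_{K_p}\omega_+(u^{-1}ku)\,dk\Big)^{1/2}=\dim\tau\cdot\omega_+(u).
\]
Only types that factor through $\GL_N(\bz/p^{2\ell})$ occur. The small ones among them occur in the permutation representation on the cosets of $K_p'$ modulo $p^{2\ell}$. Such a coset is determined by $20$ columns and a determinant. Hence
\begin{equation}\label{smallbound}
\|\mpp\pi_p(u)\xi\|^2\leqs p^{2\ell(20N+1)}\omega_+(u).
\end{equation}

Put $\beta=\frac N4-2$. The standard bound for spherical functions gives
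\[
\omega_+(u)\ll\Big(1+\sum_i\lambda_i\Big)^{O(1)}\prod_{i=1}^cp^{-(N+1-2i-\frac N2-2)\lambda_i}
\ll p^{-\beta\sum_i\lambda_i}\leqs p^{-c\beta\ell}\,p^{\beta\sum_ie_i}.
\]
Here $p^{\sum e_i}$ is the index in $\bz_p^c$ of the column span of $X$. There are $O(p^{jc})$ subgroups of index $p^j$, and all the columns of $X$ lie in a given one with probability $p^{-j(d-c)}$. Since $\beta+c<d-c$, the mean of $p^{\beta\sum e_i}$ is finite. Thus $\int_{Y_\ell}\omega_+(u)\,du\ll p^{-c\beta\ell}$. For $N\geqs2000$ we have $c\beta\geqs(\frac N8-1)(\frac N4-2)\geqs56N+2$, so \eqref{smallbound} gives the lemma.
\end{proof}

\section{The Automorphic Spectrum}

In this section we split $L^2([G])$ into a part that has only small $K_p$-types and a part whose matrix coefficients decay rapidly.

\subsection{Cuspidal representations}\label{sec-cusp}

Let $\sigma$ be an irreducible cuspidal automorphic representation of $G'=\UU(V')$, and put $N'=\dim V'$. Below, $\eta$ is a unitary Hecke character of $E$, $\eta^c$ is its Galois conjugate, and $S$ is a sufficiently large finite set of places. We quote three results.

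\smallskip
(A) \emph{Weak base change} \cite{mok}, \cite[Theorem 2.1]{chen-zou}. There are conjugate self-dual cuspidal representations $\tau_i$ of $\GL_{n_i}(\ba_E)$ and integers $a_i\geqs1$, with $\sum n_ia_i=N'$, such that
\[
L^S(s,\sigma\times\eta)=\prod_i\prod_{j=1}^{a_i}L^S\big(s+\tfrac{a_i+1}2-j,\tau_i\otimes\eta\big).
\]
Put $a(\sigma)=\max a_i$. By the theorem of Jacquet and Shalika, this product is holomorphic and nonzero in $\re(s)>\frac{a(\sigma)+1}2$.

\smallskip
(B) \emph{Holomorphy} \cite[\S9]{yamana}. If $\eta\eta^c$ is not a power of the idele norm, the complete $L$-function $\prod_vL(s,\sigma_v\times\eta_v)$ is entire.

\smallskip
(C) \emph{Poles and theta lifts} \cite{jiang-wu,wu}. Suppose $\eta$ is conjugate self-dual and $L^S(s,\sigma\times\eta)$ has a pole at $\frac{a+1}2$, where $a\geqs1$ is an integer. Then $\sigma$ has a nonzero theta lift to $\UU(W)$ for some skew-Hermitian space $W$ with $\dim W\leqs N'-a$. The first nonzero lift in a Witt tower is cuspidal, and $\sigma$ is in turn its theta lift. Here we allow all additive characters and all splitting characters, and a lift from $W=0$ is a character.

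\begin{proposition}\label{cuspidal}
\emph{(i)} Every local component of $\sigma$ has exponent at most $\frac{a(\sigma)+1}2$.\\
\emph{(ii)} If $a(\sigma)>\frac{N'}2$, then $\sigma$ is the theta lift of a cuspidal representation of some $\UU(W)$ with $\dim W\leqs N'-a(\sigma)$.
\end{proposition}

\begin{proof}
Write $a=a(\sigma)$.

(i) Fix a place $v$, a unitary character $\chi$ of $E_v^\times$, and a split prime $v'\neq v$. The product of the maximal compact subgroups of $E_v^\times$ and $E_{v'}^\times$ embeds in the idele class group. So there is a unitary Hecke character $\eta$ which agrees with $\chi$ on the maximal compact subgroup of $E_v^\times$ and for which $\eta\eta^c$ is ramified above $v'$. By (A), (B) and the nonvanishing of local factors, $L(s,\sigma_v\times\eta_v)$ is holomorphic in $\re(s)>\frac{a+1}2$. Replacing $\eta_v$ by $\chi$ only moves the poles vertically. Now apply Lemma \ref{pole}.

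(ii) There is exactly one index $i$ with $a_i=a$, and $\tau_i$ is a character. Take $\eta=\tau_i^{-1}$. The factors with this index are $\zeta_E^S(s+\frac{a+1}2-j)$ for $1\leqs j\leqs a$, and their product has a pole at $s=\frac{a+1}2$. At that point the other factors are in their region of absolute convergence. Now apply (C).
\end{proof}

\subsection{A splitting of $L^2([G])$}

\begin{proposition}\label{split}
There is a $G(\ba)$-invariant orthogonal decomposition $L^2([G])=L_1\oplus L_2$ with the following properties.
\begin{itemize}
\item[(i)] For every good prime $p$, all $K_p$-types of $L_1$ are small.
\item[(ii)] $L_2$ is a direct integral of irreducible representations all of whose local components have exponent at most $\frac{N-18}2$.
\end{itemize}
\end{proposition}

\begin{proof}
Put a cuspidal representation $\pi$ in $L_1$ if $a(\pi)\geqs N-20$, and in $L_2$ otherwise. By Langlands' spectral decomposition, the orthogonal complement of the cusp forms is an orthogonal sum of invariant subspaces indexed by the irreducible automorphic representations $\sigma$ of $M$. These $\sigma$ are cuspidal because $M$ is anisotropic. Each constituent $\pi$ of the subspace indexed by $\sigma$ is a subquotient of $\Ind_P^G(\chi|\cdot|_E^\lambda\otimes\sigma)$, with $\chi$ unitary and $\lambda\geqs0$. Put this subspace in $L_1$ if $a(\sigma)\geqs N-20$, and in $L_2$ otherwise.

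(i) A cuspidal $\pi$ in $L_1$ is a theta lift from a space of dimension $r\leqs20$. Hence, up to a character of the determinant, $\pi_p$ is a quotient of $\ms(\mathrm{Mat}_{N\times r}(\bq_p))$. The stabilizer in $K_p$ of any such matrix contains a conjugate of $K_p'$. By Frobenius reciprocity every $K_p$-type of $\pi_p$ is small.

In the non-cuspidal case $\sigma$ is a lift from a space of dimension at most $18$. For the same reason, every $\GL_d(\bz_p)$-type of $\sigma_p$ has a vector fixed by the subgroup of $\SL_d(\bz_p)$ that fixes the first $18$ basis vectors. Reordering the inducing data does not change the composition factors, so $\pi_p$ is a subquotient of $\chi_1\times\chi_2\times\sigma_p$ for two characters $\chi_1,\chi_2$. The group $K_p'$ lies in the parabolic subgroup of type $(1,1,d)$, and its image in the Levi subgroup lies in the subgroup of $\SL_d(\bz_p)$ just described. Frobenius reciprocity again shows that all $K_p$-types are small.

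(ii) For cuspidal $\pi$ this follows from Proposition \ref{cuspidal}(i). In the non-cuspidal case that proposition shows that every $\sigma_v$ has exponent at most $\kappa_0=\frac{N-20}2$. We claim that $\lambda\leqs\kappa_0+1$. Choose a split prime $v$ at which $\pi$, $\sigma$ and $\chi$ are unramified. The real Satake exponents of $\pi_v$ are $\lambda$, $-\lambda$ and those of $\sigma_v$. By Tadi\'c's classification \cite{tadic}, the unitary representation $\pi_v$ is induced from unitary characters of general linear groups twisted by $|\det|^\alpha$ with $|\alpha|<\frac12$. If $\lambda>\kappa_0+1$, then $\lambda$ is the largest exponent, and so $\lambda-1$ is also an exponent. It must come from $\sigma_v$, which is impossible. This proves the claim. The assertion now follows from the definition at $\infty$, and from the geometric lemma at the finite places.
\end{proof}

\section{The Horospherical Period of a Product of Cusp Forms}

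For a continuous function $\Phi$ on $[G]$ put
\[
\Lambda_y(\Phi)=\int_{[J]}\Phi(ja_y)\,dj.
\]
We estimate this period for $\Phi=R(z(x))\varphi\cdot\overline\varphi$. The main result is Proposition \ref{key}.

\subsection{Restriction to $[J]$}

The Lie algebras of $J$ and $B$ are complementary in that of $G$. The image of $[J]$ in $[G]/K_f$ is a finite union of compact $J(\br)$-orbits. Therefore, if $\Omega$ is a compact neighborhood of $1$ in $B(\br)$, the map $(j,b)\mapsto jb$ sends the measure $dj\,db$ on $[J]\times\Omega$ to a measure on $[G]/K_f$ with bounded density. We use this twice.

\begin{lemma}\label{equi}
Let $\Phi$ be a smooth function on $[G]$, right invariant under an open subgroup of $G(\ba_f)$. If $\Phi$ and its first derivatives are bounded, then $\Lambda_y(\Phi)\to\int_{[G]}\Phi$ as $y\to0$.
\end{lemma}

\begin{proof}
This is Margulis' thickening argument. We may assume that $K_f$ fixes $\Phi$. Let $\varpi$ be the density above, normalized to have mass $1$. For $y\leqs1$, conjugation by $a_y^{-1}$ does not expand $B(\br)$. Hence $\langle R(a_y)\Phi,\varpi\rangle-\Lambda_y(\Phi)$ is uniformly small when $\Omega$ is small. By the Howe--Moore theorem and strong approximation, $R(a_y)\Phi$ converges weakly to the projection $\Phi_0$ of $\Phi$ to the functions that factor through $\det$. Since $\det$ sends the measure on $[J]$ to the Haar measure on $[\UU(1)]$, we have $\langle\Phi_0,\varpi\rangle=\int_{[G]}\Phi$.
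\end{proof}

Fix bases of the Lie algebras of $T(\br)$ and $U^-(\br)$. For $h\geqs1$, let $\mathcal B_h$ be their union, with the two basis vectors for $T(\br)$ divided by $h$.

\begin{lemma}\label{trace}
Let $\Psi$ be a smooth function on $[G]$, right invariant under an open subgroup $K_\Psi\subset K_f$. Let $\mu$ be the measure of $(J(\ba_f)\cap K_f)K_\Psi$ for the probability Haar measure on $K_f$. Then
\[
\int_{[J]}|\Psi(j)|^2\,dj\ll h^2\mu^{-1}\sum_D\|D\Psi\|_{L^2([G])}^2,
\]
where $D$ runs over the monomials in $\mathcal B_h$ of degree bounded in terms of $N$.
\end{lemma}

\begin{proof}
Apply Sobolev's inequality on a box of side $1/h$ in the two-dimensional group $T(\br)$, and then on a unit box in $U^-(\br)$. For a fixed $\Omega$ this gives
\[
|\Psi(j)|^2\ll h^2\sum_D\int_\Omega|D\Psi(jb)|^2\,db.
\]
The integral $\int_{[J]}|D\Psi(jbk)|^2dj$ takes the same value for all $k\in(J(\ba_f)\cap K_f)K_\Psi$. Hence
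\[
\int_\Omega\int_{[J]}|D\Psi(jb)|^2\,dj\,db\leqs\mu^{-1}\int_\Omega\int_{[J]}\int_{K_f}|D\Psi(jbk)|^2\,dk\,dj\,db\ll\mu^{-1}\|D\Psi\|^2.\qedhere
\]
\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{key}
Let $\pi$ be a non-exceptional irreducible cuspidal automorphic representation of $G(\ba)$, and let $\varphi\in\pi$. For all $x\in\ba$ and $0<y\leqs H(x)^{-2}$,
\[
\Lambda_y\big(R(z(x))\varphi\cdot\overline\varphi\big)\ll H(x)^{-7/3}.
\]
\end{proposition}

\begin{proof}
Choose $N_0$ so that $K_f$ fixes $\varphi$. Write $z=z(x)$ and $H=H(x)=hq$, where $h=\max(1,|x_\infty|)$. Thus $q$ is the least positive integer with $qx_f\in\widehat\bz$.

Fix two good primes once and for all. At least one of them, say $p$, satisfies $\max(1,|x_p|_p)\leqs H^{1/2}$. Let $\ell\geqs0$ be the least integer with $p^{2N\ell}\geqs H$, so that $p^{2N\ell}\asymp H$. Let $\mathcal A=\int_{Y_\ell}R(u)\,du$, which is an orthogonal projection on $L^2([G])$.

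\smallskip
\emph{Step 1.} We first show that for fixed $K_f$-invariant vectors $\varphi_1,\varphi_2\in\pi$,
\begin{equation}\label{l2}
\big\|\mathcal A\big(R(z)\varphi_1\cdot\overline{\varphi_2}\big)\big\|^2\ll H^{-8}.
\end{equation}
For $u\in Y_\ell$ put $\xi_{i,u}=R(u)\varphi_i\cdot\overline{\varphi_i}$. Since $u$ commutes with $z$, the left side of \eqref{l2} equals
\begin{equation}\label{swap}
\int_{Y_\ell}\int_{[G]}\varphi_1(guz)\overline{\varphi_2(gu)}\;\overline{\varphi_1(gz)}\varphi_2(g)\,dg\,du
=\int_{Y_\ell}\langle R(z)\xi_{1,u},\xi_{2,u}\rangle\,du.
\end{equation}
Cusp forms are bounded, so the functions $\xi_{i,u}$ are uniformly bounded. They are fixed by $K_v$ for finite $v\neq p$, and their $K_\infty$-types lie in a fixed finite set. Decompose them by Proposition \ref{split}. On $L_2$, Lemma \ref{decay} applies with $A=17$. On $L_1$, the projection $\mpp$ is the identity. By the choice of $p$ we obtain
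\[
|\langle R(z)\xi_{1,u},\xi_{2,u}\rangle|\ll H^{-17/2+\epsilon}+\|\mpp\xi_{1,u}\|\,\|\mpp\xi_{2,u}\|.
\]
Multiplication by the $K_p$-invariant function $\overline{\varphi_i}$ commutes with $\mpp$, so $\|\mpp\xi_{i,u}\|\ll\|\mpp R(u)\varphi_i\|$.

As $\pi$ is not exceptional, Proposition \ref{cuspidal}(ii) gives $a(\pi)\leqs\frac N2+1$. By part (i) of that proposition, $\pi_p$ has exponent at most $\frac N4+1$. Lemma \ref{small} and the Cauchy--Schwarz inequality now bound \eqref{swap} by $O(H^{-17/2+\epsilon}+p^{-16N\ell})$. This proves \eqref{l2}.

\smallskip
\emph{Step 2.} The measure on $[J]$ is invariant under right translation by $Y_\ell$ and under conjugation by the rational element $t(q)$. Put $g_0=t(q)a_y$, which commutes with $Y_\ell$. Then
\[
\Lambda_y\big(R(z)\varphi\cdot\overline\varphi\big)=\int_{[J]}\Psi(j)\,dj,\qquad
\Psi=R(g_0)\mathcal A\big(R(z)\varphi\cdot\overline\varphi\big).
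\]
We determine the smoothness of $\Psi$ along $B$. Put $Z=z(1)-1$. For any matrix $X$,
\begin{equation}\label{conj}
z^{-1}Xz=X+x(XZ-ZX)-x^2ZXZ,
\end{equation}
and $ZXZ$ depends only on the lower left corner entry of $X$. For a scalar $b=\bar b$, the map $X\mapsto t(b)^{-1}Xt(b)$ multiplies the two blocks just below the diagonal by $b$, and the lower left corner by $b^2$.

If $v\nmid pq$ is a finite place, $\Psi$ is $K_v$-invariant. Let $v\mid pq$, and let $k=t(b)u^-\in B(\bq_v)\cap K_v$ satisfy $b\equiv1\pmod{N_0q}$. If $v=p$, require also $u^-\equiv1\pmod{p^\ell}$. For $u\in Y_\ell$, the element $u^{-1}ku$ lies in $B(\bq_v)\cap K_v$ and has the same diagonal as $k$. Hence $k'=(g_0u)^{-1}k\,g_0u$ is congruent to $1$ modulo $N_0q$, and its lower left corner is divisible by $N_0q^2$. By \eqref{conj} with $X=k'-1$, both $k'$ and $z^{-1}k'z$ lie in $K_v$. Thus $k$ fixes $\Psi$.

These elements $k$ form a subgroup of $B(\bq_v)\cap K_v$ of index at most $|q|_v^{-2}$, with an extra factor $p^{(2d+1)\ell}\leqs p^{2N\ell}$ when $v=p$. The open cell $(J(\bq_v)\cap K_v)(B(\bq_v)\cap K_v)$ has measure bounded below in $K_v$, uniformly in $v$. So the stabilizer of $\Psi$ in $K_f$ satisfies, in the notation of Lemma \ref{trace},
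\begin{equation}\label{mu}
\mu^{-1}\ll q^{2+\epsilon}p^{2N\ell}\ll q^{2+\epsilon}H.
\end{equation}

At the real place $g_0=t(q\sqrt y)$, and $q\sqrt y\leqs1/h$ by hypothesis. So for $X\in\mathcal B_h$, the matrix $X'=g_0^{-1}Xg_0$ has entries $O(1/h)$ and lower left corner $O(1/h^2)$. By \eqref{conj}, both $X'$ and $z^{-1}X'z$ are bounded. By the Leibniz rule, each $D\Psi$ in Lemma \ref{trace} is a linear combination, with bounded coefficients, of functions
\[
R(g_0)\mathcal A\big(R(z)\varphi_1\cdot\overline{\varphi_2}\big),
\]
where $\varphi_1,\varphi_2$ run over a fixed finite set of derivatives of $\varphi$.

\smallskip
\emph{Step 3.} The operator $R(g_0)$ is unitary. Lemma \ref{trace}, \eqref{mu} and \eqref{l2} therefore give
\[
\big|\Lambda_y\big(R(z)\varphi\cdot\overline\varphi\big)\big|^2\leqs\int_{[J]}|\Psi(j)|^2\,dj\ll h^2q^{2+\epsilon}H\cdot H^{-8}\ll H^{-5+\epsilon}.\qedhere
\]
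\end{proof}

\section{The Fourier--Jacobi Coefficients of Theta Lifts}

We now treat the exceptional representations. Let $W$ be a skew-Hermitian space of dimension $r$, with $1\leqs r<\frac d2$, and let $\omega$ be a Weil representation of $G(\ba)\times\UU(W)(\ba)$.

\subsection{The mixed model}

Let $(\omega_0,\ms_0)$ be the Weil representation attached to $V_0\otimes W$. Write $\rho$ for the action of its Heisenberg group and $\vartheta$ for its theta functional. In the mixed model, $\omega$ acts on Schwartz functions $\phi:W(\ba)\to\ms_0$. Up to scalars of absolute value one that do not depend on $w$,
\begin{align*}
\omega(z(x))\phi(w)&=\psi(xQ(w))\phi(w),& \omega(a_y)\phi(w)&=y^{r/2}\phi(\sqrt y\,w),\\
\omega(u(\xi))\phi(w)&=\rho(\xi\otimes w)\phi(w),& \omega(g_1,g')\phi(w)&=\omega_0(g_1,g')\phi(g'^{-1}w).
\end{align*}
Here $Q(w)$ is a fixed nonzero rational multiple of $\delta\langle w,w\rangle$, the element $u(\xi)\in U(\ba)$ is the standard lift of $\xi\in V_0(\ba)$, and $g_1\in M(\ba)$, $g'\in\UU(W)(\ba)$. The scalar $\sqrt y$ acts at the real place only. The theta kernel is
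\[
\Theta_\phi(g,g')=\sum_{w\in W}\vartheta\big(\omega(g,g')\phi(w)\big).
\]
Every vector in the Fock model is a finite sum of tensors $\phi=\phi_1\otimes\phi_0$, with $\phi_1\in\ms(W(\ba))$ and $\phi_0\in\ms_0$. We fix such a tensor and write $\|g'\|\geqs1$ for an adelic height of $g'$.

\subsection{The estimate of the theta kernel}

\begin{lemma}\label{kernel}
There is a constant $C$ such that $\mn_m(\Theta_\phi(\cdot,g'))\ll m^{-1+\epsilon}\|g'\|^C$.
\end{lemma}

\begin{proof}
The constant $C$ may change from line to line.

\smallskip
\emph{Step 1.} The $m$-th coefficient of $\Theta_\phi$ is the sum over $Q(w)=m$. Therefore
\begin{equation}\label{expand}
\mn_m(\Theta_\phi(\cdot,g'))\leqs m^{-r}\sum_{Q(w)=Q(w')=m}\big|\phi_1(g'^{-1}w/\sqrt m)\,\phi_1(g'^{-1}w'/\sqrt m)\big|\,\sup_{g_1}|I(w,w')|,
\end{equation}
where $g_1$ runs over a compact subset of $M(\ba)$ and
\[
I(w,w')=\int_{[V_0]}\vartheta\big(\rho(\xi\otimes w)\omega_0(g_1,g')\phi_0\big)\,
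\overline{\vartheta\big(\rho(\xi\otimes w')\omega_0(g_1,g')\phi_0\big)}\,d\xi.
\]

\smallskip
\emph{Step 2.} Let $W^\square=W\oplus W^-$, where $W^-$ carries the opposite form. The vector $\zeta=(w,w')$ is nonzero and isotropic. Fix a Lagrangian $\ml_0\subset W^\square$ with basis $\zeta_1,\dots,\zeta_r$. Let $\Delta$ be the function on $\UU(W^\square)(\ba)$ which equals $|\det(g|_{\ml_0})|_E$ on the stabilizer of $\ml_0$ and is right invariant under a maximal compact subgroup. For a rational Lagrangian $\ml=\gamma^{-1}\ml_0$ put $H(\ml)=\Delta(\gamma)^{-1}$. This is comparable to the height of $\ml$ in the Pl\"ucker embedding. The convergence of the Siegel Eisenstein series says that
\begin{equation}\label{godement}
\sum_\ml H(\ml)^{-s}<\infty\qquad(s>r).
\end{equation}
We claim that there is a rational Lagrangian $\ml\ni\zeta$, independent of $g_1$, with
\begin{equation}\label{majorant}
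|I(w,w')|\ll\|g'\|^C\,H(\ml)^{-d/2}.
\end{equation}

Realize $\omega_0\otimes\overline{\omega_0}$ in the Schr\"odinger model $\ms(V_0(\ba)^r)$ of the Weil representation $\omega^\square$ for $V_0\otimes W^\square$ attached to $\ml_0$. In this model $\rho(\xi\otimes\zeta_1)$ is multiplication by the character that pairs $\xi$ with the first variable. By Witt's theorem there is $\gamma\in\UU(W^\square)(\bq)$ with $\gamma\zeta=\zeta_1$. The theta functional is $\gamma$-invariant, so
\[
|I(w,w')|=\Big|\sum_{v_2,\dots,v_r\in V_0}\omega^\square(g)\phi^\square(0,v_2,\dots,v_r)\Big|,\qquad g=\gamma\cdot(g',g'),
\]
where $\phi^\square$ depends on $g_1$ and stays in a bounded set of Schwartz functions.

As a function of $g$, the right side is left invariant under the adelic unipotent radical of the stabilizer of $E\zeta_1$. It is also left invariant under the rational points of the factor $\UU(r-1,r-1)$ of the Levi subgroup. By reduction theory for that factor, we may change $\gamma$ so that, modulo this unipotent radical, $g$ is a diagonal element times an element of a fixed compact set. The diagonal element acts on $\ml_0$ by ideles $b_1,\dots,b_r$ with $|b_i|_E\gg1$ for $i\geqs2$. It dilates the $i$-th variable by $b_i$ and multiplies absolute values by $\prod_i|b_i|_E^{d/2}$. The sum over $v_2,\dots,v_r$ of the dilated Schwartz function is bounded. Hence $|I(w,w')|\ll\Delta(g)^{d/2}\ll\|g'\|^C\Delta(\gamma)^{d/2}$, which is \eqref{majorant} with $\ml=\gamma^{-1}\ml_0$.

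\smallskip
\emph{Step 3.} Fix a basis of $W$. The vectors $\zeta$ that contribute to \eqref{expand} lie in $\nu^{-1}\mo^{2r}$ for an integer $\nu\ll\|g'\|^C$. For a given $\ml$ and $X\geqs\sqrt m$, we claim that
\begin{equation}\label{count}
\#\{\zeta=(w,w')\in\ml\cap\nu^{-1}\mo^{2r}:\ |\zeta|\leqs X,\ Q(w)=m\}\ll(\nu X)^{2r-2+\epsilon}H(\ml)^\epsilon.
\end{equation}
Some $r$ of the $2r$ coordinates identify $\ml$ with $E^r$. In these coordinates $Q(w)$ is a Hermitian form whose coefficients have numerators and denominators $O(H(\ml)^C)$. If this form vanishes, there are no solutions. Otherwise it is nonzero at some $\zeta_0\in\mo^r$ with bounded entries. The points to be counted lie on $O((\nu X)^{2r-2})$ affine lines parallel to $E\zeta_0$. On each line, completing the square turns $Q(w)=m$ into a norm equation in $\mo$ whose right side has size $O((\nu XH(\ml))^C)$. The divisor bound gives \eqref{count}.

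Insert \eqref{majorant} in \eqref{expand} and group the vectors $\zeta$ according to $\ml$. Then \eqref{count} and the rapid decay of $\phi_1$ give
\[
\mn_m(\Theta_\phi(\cdot,g'))\ll m^{-r}\,m^{r-1+\epsilon}\,\|g'\|^C\sum_\ml H(\ml)^{-d/2+\epsilon}.
\]
The last sum converges by \eqref{godement}, because $r<\frac d2$.
\end{proof}

\begin{proposition}\label{exceptional}
If $\pi$ is exceptional and $\varphi\in\pi$, then $\mn_m(\varphi)\ll m^{-1+\epsilon}$.
\end{proposition}

\begin{proof}
A character is not cuspidal on $G$, so $r\geqs1$. The form $\varphi$ is a finite sum of integrals of kernels $\Theta_\phi(\cdot,g')$ against cusp forms on $[\UU(W)]$. These cusp forms decrease rapidly, and $\mn_m^{1/2}$ is a seminorm. So the result follows from Lemma \ref{kernel} and Minkowski's inequality.
\end{proof}

\section{The Norms of Fourier--Jacobi Coefficients}

We now combine the two cases.

\begin{theorem}\label{main}
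Suppose $n\geqs2000$, and let $m\geqs1$ be rational.\\
\emph{(i)} Every cusp form $\varphi$ on $[G]$ satisfies $\mn_m(\varphi)\ll_{\varphi,\epsilon}m^{-1+\epsilon}$.\\
\emph{(ii)} Let $\pi$ be a non-exceptional irreducible cuspidal automorphic representation, and let $\varphi\in\pi$. Then $\mn_m(\varphi)\ll_\varphi m^{-1}$. If $\varphi=\otimes_v\varphi_v$ and the local inner products multiply to the Petersson product, then as $m\to\infty$,
\[
m\,\mn_m(\varphi)=\int_\br\langle\pi_\infty(z(x))\varphi_\infty,\varphi_\infty\rangle\psi_\infty(-x)\,dx\cdot
\prod_p\int_{\bq_p}\langle\pi_p(z(x))\varphi_p,\varphi_p\rangle\psi_p(-mx)\,dx+o(1),
\]
and the product converges absolutely as an integral over $\ba$.
\end{theorem}

\begin{proof}
We begin with (ii). Put $\Phi_x=R(z(x))\varphi\cdot\overline\varphi$. Since the elements $z(\alpha)$ are central in $J$,
\[
\mn_m(\varphi)=\int_{\bq\backslash\ba}\psi(-m\alpha)\int_{[J]}\varphi(jz(\alpha)a_{1/m})\overline{\varphi(ja_{1/m})}\,dj\,d\alpha.
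\]
We have $z(\alpha)a_{1/m}=a_{1/m}z(x)$ with $x=(m\alpha_\infty,\alpha_f)$. Hence
\begin{equation}\label{circle}
m\,\mn_m(\varphi)=\int_{\mathcal D_m}\Lambda_{1/m}(\Phi_x)\,\psi_\infty(-x_\infty)\psi_f(-mx_f)\,dx,
\end{equation}
where $\mathcal D_m$ is any fundamental domain in $\ba$ for the lattice $\{(m\alpha,\alpha):\alpha\in\bq\}$.

Choose $\mathcal D_m$ to contain an element of least height from each coset. Every coset is represented by some $(m\alpha_\infty,\alpha_f)$ with $\alpha_f\in\widehat\bz$. By Dirichlet's theorem there is a reduced fraction $b/q$ with $q\leqs\sqrt m$ and $|q\alpha_\infty-b|\leqs1/\sqrt m$. Subtracting $b/q$ gives a representative of height $\max(q,m|q\alpha_\infty-b|)\leqs\sqrt m$. So $H(x)\leqs\sqrt m$ on $\mathcal D_m$, and Proposition \ref{key} gives
\[
1_{\mathcal D_m}(x)\,|\Lambda_{1/m}(\Phi_x)|\ll H(x)^{-7/3}.
\]
The right side is integrable on $\ba$ and independent of $m$. This proves $\mn_m(\varphi)\ll m^{-1}$.

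Now fix $x$. If $x+(m\alpha,\alpha)$ has height at most $H(x)$, then $\alpha\in\bq$ has denominator at most $H(x)^2$ and $|\alpha|\leqs2H(x)/m$. For large $m$ this forces $\alpha=0$, so $x\in\mathcal D_m$. By Lemma \ref{equi}, the function $1_{\mathcal D_m}(x)\Lambda_{1/m}(\Phi_x)$ converges pointwise to $\langle R(z(x))\varphi,\varphi\rangle$. By dominated convergence it converges in $L^1(\ba)$. Substituting the limit in \eqref{circle} and factoring the integral completes the proof of (ii).

A cusp form is a finite sum of vectors in irreducible cuspidal representations, and $\mn_m^{1/2}$ is a seminorm. So (i) follows from (ii) and Proposition \ref{exceptional}.
\end{proof}

\begin{proof}[Proof of the theorem in the introduction]
Choose $e$ to represent the cusp. We may normalize the coordinates so that $z(x)$ acts by $\tau\mapsto\tau+x$ and $K_\infty$ fixes $(i,0)$. Choose $K_f$ so that $G(\bq)\cap K_f$ lies in the given congruence subgroup. Lift $F$ to a right $K_f$-invariant function $\varphi$ on $G(\bq)\backslash G(\bq)G(\br)K_f$, and extend it by zero to $[G]$. Then $\varphi$ is a cusp form. If $u\in U(\br)$ lies above $w\in\bc^{n-1}$, then
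\[
|\varphi_m(ua_{1/m})|^2=e^{-4\pi}m^{-k}|F_m(w)|^2e^{-4\pi mQ_0(w)}.
\]
The function $j\mapsto|\varphi_m(ja_{1/m})|$ is right invariant under $M(\br)$ and $J(\ba_f)\cap K_f$. Restricting the integral that defines $\mn_m(\varphi)$ to the open orbit of $J(\br)(J(\ba_f)\cap K_f)$ through the identity, we obtain
\[
\|F_m\|^2\ll m^k\,\mn_m(\varphi)\ll m^{k-1+\epsilon}.\qedhere
\]
\end{proof}

\end{document}
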